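\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\BE}{\mathbb{E}}\newcommand{\BF}{\mathbb{F}}\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BV}{\mathbb{V}}\newcommand{\BX}{\mathbb{X}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}\newcommand{\CF}{\mathcal{F}}\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}\newcommand{\CO}{\mathcal{O}}\newcommand{\CS}{\mathcal{S}}
\newcommand{\CY}{\mathcal{Y}}\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\bu}{\mathbf{u}}\newcommand{\bv}{\mathbf{v}}\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}\newcommand{\fr}{\mathbf{f}}\newcommand{\one}{\mathbf{1}}
\newcommand{\sF}{\mathsf{F}}\newcommand{\sV}{\mathsf{V}}
\newcommand{\PDen}{\partial\mathrm{Den}}\newcommand{\red}{\mathrm{red}}
\newcommand{\Dotimes}{\otimes^{\mathbb{L}}}\newcommand{\wh}{\widehat}
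\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\numberwithin{equation}{subsection}

\title[A local proof of the Kudla--Rapoport conjecture]{A local proof of the Kudla--Rapoport conjecture for unramified maximal parahoric level}
\author{Claude}
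\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short local proof of the Kudla--Rapoport conjecture for unramified unitary groups at maximal parahoric level. It covers all mixed cycles over every $p$-adic field with $p$ odd. The theorem is due to Y.~Luo, whose proof is global. Our main step is an elementary proof of the local modularity of special divisors along an arbitrary curve in the reduced locus. Neither Shimura varieties nor the Tate conjecture are used.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Kudla and Rapoport \cite{KR11,KR14} reduced the nonsingular, non-archimedean part of the arithmetic Siegel--Weil formula to a local identity. It equates intersection numbers of special divisors on unitary Rapoport--Zink spaces with derivatives of local densities. At hyperspecial level the identity was proved by C.~Li and W.~Zhang \cite{LZ22}. Their argument is Fourier analytic, and its geometric input is the Tate conjecture for certain Deligne--Lusztig varieties.

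At a general maximal parahoric level there are two kinds of special divisors, and the analytic side needs correction terms. The conjecture in this setting was formulated by S.~Cho \cite{Cho22}. Cho, He and Z.~Zhang \cite{CHZ23} extended the method of \cite{LZ22} to divisors of one kind, assuming a version of the Tate conjecture. Luo \cite{Luo25} then proved the full conjecture by a global argument. That proof uses integral models of Shimura varieties and their uniformization, the modularity of arithmetic theta series, the archimedean arithmetic Siegel--Weil formula, and Cho's duality theorem for weighted densities.

In this paper we prove Luo's theorem without any of these inputs, and without the main theorem of \cite{LZ22}. The only intersection number that we quote is Gross's formula in rank one.

\subsection{The Kudla--Rapoport conjecture}
Let $p$ be odd, and let $F_0/\BQ_p$ be a finite extension with uniformizer $\varpi$ and residue field $\BF_q$. Let $F/F_0$ be the unramified quadratic extension. A hermitian $O_F$-lattice $M$ with dual $M^\sharp$ is a \emph{vertex lattice of type $t$} if $\varpi M^\sharp\subset M\subset M^\sharp$ and $M^\sharp/M$ has length $t$. For a \emph{weight vector} $\bw=(w_i)\in\{\CZ,\CY\}^n$ we write
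\[
M^{\CZ}=M,\qquad M^{\CY}=M^\sharp,\qquad M^{\bw}=M^{w_1}\times\dots\times M^{w_n}.
\]
We denote by $a$ and $b$ the numbers of entries of $\bw$ equal to $\CZ$ and to $\CY$.

Fix $n\ge1$ and $0\le h\le n$. Let $\CN=\CN_n^{[h]}$ be the unitary Rapoport--Zink space of signature $(n-1,1)$ and type $h$ (\S\ref{sec:RZ}). There are two hermitian spaces of dimension $n$. One of them, $V$, contains a vertex lattice of type $h$. The other is the space $\BV$ of special quasi-homomorphisms. A nonzero $u\in\BV$ defines divisors $\CZ(u,\CZ)=\CZ(u)$ and $\CZ(u,\CY)=\CY(u)$ on $\CN$. For a basis $\bu$ of $\BV$ put
\[
\Int(\bu,\bw)=\chi\bigl(\CN,\CO_{\CZ(u_1,w_1)}\Dotimes\cdots\Dotimes\CO_{\CZ(u_n,w_n)}\bigr).
\]

Fix an unramified character $\psi$ of $F_0$, and use self-dual measures throughout. For a vertex lattice $M$ of any rank and a nonsingular $T\in\Herm_n(F)$ put
\begin{equation}\label{eq:alpha}
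\alpha(M;T,\bw)=\int_{\Herm_n(F)}\int_{M^{\bw}}\psi\bigl(\tr B((\bx,\bx)-T)\bigr)\,d\bx\,dB .
\end{equation}
The outer integral is taken over $\varpi^{-N}\Herm_n(O_F)$ for $N\gg0$. By Fourier inversion, \eqref{eq:alpha} is the density at $T$ of the push-forward of $d\bx|_{M^\bw}$ under the moment map $\bx\mapsto(\bx,\bx)$.

Let $L^{[t]}$ be a vertex lattice of rank $n$ and type $t$, and let $\phi^{[t]}_\bw$ be the characteristic function of $(L^{[t]})^\bw$. The \emph{weighted local density} is
\[
\alpha_T(r,\phi_\bw^{[t]})=\alpha\bigl(L^{[t]}\oplus\langle1\rangle^{2r};T,\bw\bigr).
\]
It is a polynomial in $X=q^{-2r}$, and $\alpha'_T(0,\phi^{[t]}_\bw)$ denotes the result of applying $-\frac{d}{dX}\big|_{X=1}$ to it. Let $K_n^{[t]}$ be the stabilizer of $L^{[t]}$ in the unitary group. The group is identified with a nonsingular fiber of the moment map and carries the fiber measure. Thus, for a basis $\bv$ of $L^{[t]}\otimes F$,
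\begin{equation}\label{eq:count}
\alpha_{(\bv,\bv)}(0,\phi^{[t]}_\bw)=\vol(K_n^{[t]})\cdot\#\{\text{vertex lattices $L$ of type $t$ with }\bv\in L^\bw\}.
\end{equation}

Let $I_h=\{t: 0\le t<h,\ t\equiv h-1 \bmod 2\}$. Define constants $\beta_t$, for $t\in I_h$, by the equations
\begin{equation}\label{eq:beta}
\alpha'_{S}(0,\phi^{[h]}_{\CZ^n})=\sum_{t\in I_h}\beta_t\,\alpha_S(0,\phi^{[t]}_{\CZ^n}),\qquad S=\diag(1_{n-s},\varpi 1_s),\quad s\in I_h .
\end{equation}
By \eqref{eq:count} this system is triangular with nonzero diagonal, so it has a unique solution.

\begin{theorem}[Kudla--Rapoport conjecture, \cite{Luo25}]\label{thm:main}
For every weight vector $\bw$ and every basis $\bu$ of $\BV$, with moment matrix $T$, we have
\[
\Int(\bu,\bw)=\frac{1}{\vol(K_n^{[h]})}\Bigl(\alpha'_T(0,\phi^{[h]}_\bw)-\sum_{t\in I_h}(-q^{h-t})^b\beta_t\,\alpha_T(0,\phi^{[t]}_\bw)\Bigr).
\]
\end{theorem}

We denote the right-hand side by $\PDen(\bu,\bw)$.

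\subsection{Local modularity}
Let $f^\CZ,f^\CY$ be functions on a dense subset of $\BV$. We call the pair \emph{modular} if both extend to Schwartz functions on $\BV$ and
\[
\wh{f^{\CZ}}=-q^{-h}f^{\CY}.
\]

\begin{theorem}\label{thm:modularity}
For every complete curve $C\subset\CN_\red$, the pair of functions $x\mapsto C\cdot\CZ(x)$ and $x\mapsto C\cdot\CY(x)$ is modular.
\end{theorem}

This was conjectured by Z.~Zhang \cite[Conjecture 8.2]{Zha21}, who proved it for very special curves; see also \cite[\S6]{CHZ23}. For $h=0$ it was deduced from the Tate conjecture in \cite{LZ22}. Our proof is an induction on the rank of a vector bundle on $C$.

\subsection{Proof strategy}
Fix $n-1$ of the vectors together with their weights. Let $\Delta^\CZ(x)$ and $\Delta^\CY(x)$ be the difference $\Int-\PDen$ as a function of the last vector $x$, for its two possible weights. By induction on $n$, the difference vanishes whenever some vector can be split off. This restricts the supports of $\Delta^\CZ$ and $\Delta^\CY$, and an uncertainty principle shows that a modular pair with such supports is zero. This framework comes from \cite{LZ22}. The use of both weights together is the double induction of \cite{Zha21,Luo25}.

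It remains to show that $(\Delta^\CZ,\Delta^\CY)$ is modular. Call a linear combination of $(n-1)$-tuples \emph{null} if its special cycle is zero on the generic fiber. We make three observations.
\begin{enumerate}
\item On a null combination $\Int$ is modular, by Theorem \ref{thm:modularity}.
\item On a null combination $\PDen$ is modular. Indeed, the densities satisfy a functional equation for every $X$. They vanish at $X=1$, so the equation passes to their derivatives.
\item Outside a few cases with $n\le2$, every tuple differs by a null combination from a combination of tuples in which a vector can be split off.
\end{enumerate}
So the induction step evaluates neither side.

\subsection{The structure of the paper}
In \S\ref{sec:geo} we collect the basic properties of special cycles. In \S\ref{sec:den} we write $\PDen$ as a sum of residues, deduce its cancellation law, and treat the base cases. Observations (1) and (2) are proved in \S\ref{sec:geomod} and \S\ref{sec:anamod}. In \S\ref{sec:proof} we prove (3) and carry out the induction.

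\subsection{Notation and conventions}\label{sec:notation}
We write $O=O_F$, $\breve O=O_{\breve F}$, $\BF=\overline{\BF}_q$ and
\[
\kappa=-q^{-1}.
\]
For a vector $x$ we put $\val(x)=\val((x,x))$. Direct sums of hermitian lattices and spaces are orthogonal. The lattice $M_{i,j}=\langle1\rangle^i\oplus\langle\varpi\rangle^j$ is the unique vertex lattice of rank $i+j$ and type $j$, up to isometry. The Fourier transform has kernel $\psi(\tr_{F/F_0}(x,y))$. If $\Lambda\subset\Lambda^\sharp$ has colength $k$, then $\vol(\Lambda)=q^{-k}$ and $\wh{\one_\Lambda}=q^{-k}\one_{\Lambda^\sharp}$.

A weighted vector $(u,w)$ is \emph{extremal} in the following two cases:
\begin{itemize}
\item $w=\CZ$ and $\val(u)=0$; we then put $N_u=Ou$ and $h_\flat=h$;
\item $w=\CY$ and $\val(u)=-1$; we then put $N_u=\varpi Ou$ and $h_\flat=h-1$.
\end{itemize}
It is \emph{cancellable} if moreover $0\le h_\flat\le n-1$. If $(u,w)$ is extremal and $M$ is a vertex lattice with $u\in M^w$, then $N_u\subset M$ and the orthogonal projection to $Fu$ maps $M$ into $N_u$. Hence
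\begin{equation}\label{eq:split}
M=N_u\oplus M_\flat .
\end{equation}
Given $(\bu,\bw)$ with $(u_1,w_1)$ extremal, we write $u_i=c_iu_1+u_{i,\flat}$ with $u_{i,\flat}\perp u_1$. We put $\bu_\flat=(u_{i,\flat})_{i\ge2}$ and $\bw_\flat=(w_i)_{i\ge2}$, and we consider the condition
\begin{equation}\label{eq:integral}
c_iu_1\in N_{u_1}^{w_i}\quad\text{for all }i\ge2 .
\end{equation}

\section{Rapoport--Zink spaces and special cycles}\label{sec:geo}

\subsection{Rapoport--Zink spaces}\label{sec:RZ}
The formal scheme $\CN$ over $\Spf\breve O$ classifies tuples $(X,\iota,\lambda,\rho)$. Here $X$ is a strict formal $O_{F_0}$-module of relative height $2n$, and $\iota$ is an $O$-action of signature $(n-1,1)$. The relative polarization $\lambda$ is compatible with $\iota$, and its kernel lies in $X[\varpi]$ and has order $q^{2h}$. Finally $\rho$ is a quasi-isogeny modulo $\varpi$ to a fixed supersingular object $\BX$, respecting these structures. We give $X^\vee$ the $O$-action for which $\lambda$ is linear.

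Let $\BE$ and $\overline\BE$ be the principally polarized objects of signatures $(1,0)$ and $(0,1)$, with canonical lifts $\CE$ and $\overline\CE$. Then $\BV=\Hom_O^\circ(\BE,\BX)$, with hermitian form $(x,y)=y^*\circ x$, where $y^*=\lambda_\BE^{-1}y^\vee\lambda_\BX$. The loci $\CZ(u)$ and $\CY(u)$ are those where $u$ lifts to a homomorphism $\CE\to X$, respectively $\CE\to X^\vee$. We write $\CZ(\bu,\bw)=\bigcap_i\CZ(u_i,w_i)$.

Besides Grothendieck--Messing theory for strict modules (see \cite{ACZ16} and \cite[\S3]{KRZ20}), we use the following standard facts.
\begin{itemize}
\item[(F1)] $\CN$ is locally formally of finite type, flat, and regular of dimension $n$. For $u\ne0$ the loci $\CZ(u)$ and $\CY(u)$ are Cartier divisors \cite{RZ96,Gor01,KR11,Cho18}.
\item[(F2)] $\CN_1^{[0]}=\Spf\breve O$, and there $\CZ(u)$ has length $\max(0,(\val(u)+1)/2)$ \cite{Gro86}. Also $\CN_2^{[0]}\cong\Spf\breve O[[t]]$; see \cite{KR11} and \cite[\S2]{LZ22}.
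\item[(F3)] Over any $O_{F_0}$-algebra in which $\varpi$ is nilpotent, strict formal $p$-divisible $O_{F_0}$-modules are equivalent to nilpotent $O_{F_0}$-displays \cite[Theorem 1.1]{ACZ16}.
\item[(F4)] Given two isoclinic $p$-divisible groups over $\BF[[t]]$, any homomorphism between their special fibers lifts after multiplication by a power of $p$ \cite[Corollary 3.4]{OZ02}.
\end{itemize}

\subsection{Dieudonn\'e modules}\label{sec:dieudonne}
Let $R$ be a perfect $\BF$-algebra, and let $W(R)$ be its ring of $O_{F_0}$-Witt vectors, with Frobenius $\sigma$. The covariant Dieudonn\'e module of $X\in\CN(R)$ is graded by the $O$-action, $M=M_0\oplus M_1$. The operators $\sF,\sV$ have degree one, and $\Lie(X)_1=M_1/\sV M_0$ has rank one. The module of $\BE$ has a basis $e_0,e_1$ with $\sF e_0=\sV e_0=e_1$.

We identify $x\in\BV$ with $x(e_0)$. Then $M_0[1/\varpi]=\BV\otimes_OW(R)$, and $\tau=\sV^{-1}\sF$ equals $1\otimes\sigma^2$. The polarization gives an integral pairing between $M_0$ and $M_1$ with $\langle m,\sF m'\rangle=\sigma\langle\sV m,m'\rangle$. The dual lattice of $M$ is the module of $X^\vee$, and it contains $M$ with colength $h$ in each degree. After scaling the pairing by a unit, the form
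\begin{equation}\label{eq:form}
(m,m')=\langle m,\sF m'\rangle
\end{equation}
extends the hermitian form of $\BV$.

\subsection{Cancellation and duality}
The following is also in \cite[\S5]{Cho18}.

\begin{proposition}\label{prop:geocancel}
Let $n\geq 2$ and let $(u_1,w_1)$ be cancellable. If \eqref{eq:integral} holds, then $\Int(\bu,\bw)=\Int(\bu_\flat,\bw_\flat)$, the latter computed on $\CN_{n-1}^{[h_\flat]}$. Otherwise $\Int(\bu,\bw)=0$.
\end{proposition}

\begin{proof}
Let $v$ generate $N_{u_1}$. Over $\CZ(u_1,w_1)$ both $v\colon\CE\to X$ and $u_1^*\colon X\to\CE$ are homomorphisms, and their composite $(v,u_1)$ is a unit. So $X$ splits orthogonally as $\CE\times X_\flat$, with polarization $(v,v)\lambda_\CE$ on the first factor. This identifies $\CZ(u_1,w_1)$ with $\CN_{n-1}^{[h_\flat]}$. A quasi-homomorphism to a product lifts if and only if both components do. Hence $\CZ(u_i,w_i)$ restricts to the Cartier divisor $\CZ(u_{i,\flat},w_i)$ if $c_iu_1\in N_{u_1}^{w_i}$, and to the empty set otherwise.
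\end{proof}

Let $D$ be the diagonal matrix whose $i$-th entry is $\varpi^{-1}$ if $w_i=\CZ$ and $1$ if $w_i=\CY$. Put
\[
T^\vee=\varpi DTD,
\]
and let $\bw^\vee$ be obtained from $\bw$ by exchanging $\CZ$ and $\CY$. Note that the weights play no role when $h=0$.

\begin{lemma}\label{lem:geodual}
If $h=n$, then $\Int(\bu,\bw)$ equals the intersection number on $\CN_n^{[0]}$ of a basis with moment matrix $T^\vee$.
\end{lemma}

\begin{proof}
Dividing $\lambda$ by $\varpi$ identifies $\CN_n^{[n]}$ with $\CN_n^{[0]}$ and divides the hermitian form by $\varpi$. It takes $\CZ(u)$ to $\CZ(u)$ and $\CY(u)$ to $\CZ(\varpi u)$.
\end{proof}

\subsection{Derived intersections}
Let $Z\subset\CZ(u)$ be a closed formal subscheme, with ideal $I\subset\CO_\CN$. The obstruction to lifting $u$ modulo $I^2$ is an $O$-linear map $\Fil(\CE)\to\Lie(X)\otimes I/I^2$. Since $\Fil(\CE)$ is a trivial line in degree one, we may view it as a map
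\[
o(u)\colon\Lie(X)_1^{-1}|_Z\longrightarrow I/I^2 ,
\]
which is additive in $u$. For $Z=\CZ(u)$ it is surjective, hence bijective. The same applies to $X^\vee$. So, as in \cite{How19},
\begin{equation}\label{eq:normal}
\CO(\CZ(u))|_{\CZ(u)}\cong\Lie(X)_1,\qquad \CO(\CY(u))|_{\CY(u)}\cong\Lie(X^\vee)_1 .
\end{equation}

Now let $Z$ be a quasi-compact intersection of special divisors $\CZ_1,\dots,\CZ_m$, and put $\CF=\bigoplus_i\CO(-\CZ_i)$. The derived intersection is the Koszul complex of $\CF\to\CO_\CN$. Let $[Z]^{\mathrm{der}}$ be its class in the Grothendieck group $G_0(Z)$ of coherent sheaves. Filter the complex by the powers of $I$. The graded complex is exact in large degrees, and by the Artin--Rees lemma the deep steps of the filtration are acyclic \cite[IV.A.3]{Ser00}. Therefore
\begin{equation}\label{eq:koszul}
[Z]^{\mathrm{der}}=\bigl[\text{Koszul complex of $\gr_I\CO_\CN$ with respect to }\CF|_Z\to I/I^2\bigr].
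\end{equation}

The next lemma is an easy case of Mihatsch's local constancy theorem \cite{Mih22}.

\begin{lemma}\label{lem:constancy}
Let $\bu$ be a basis of $\BV$. Then $Z=\CZ(\bu,\bw)$ is a proper scheme killed by a power of $\varpi$. Moreover $\Int(\bu',\bw)=\Int(\bu,\bw)$ for all $\bu'$ close to $\bu$.
\end{lemma}

\begin{proof}
Modulo $\varpi$, the map $\varpi\bu\colon\BE^n\to X$ is an isogeny of fixed degree. So $Z\otimes\BF$ is a projective scheme \cite[2.22]{RZ96}. The endomorphism $(\varpi\bu)^*(\varpi\bu)$ of $\Lie(\CE^n)$ factors through $\Lie(X)_0$, which has rank $n-1$. So $\det(\varpi^2T)=0$ on $Z$. This proves the first claim.

Suppose that $u_i'-u_i\in\varpi^N\sum_jOu_j$ with $N$ large. Then $\CZ(\bu',\bw)=Z$, and $o(u_i')=o(u_i)$ because $I/I^2$ is killed by a power of $\varpi$. By \eqref{eq:normal}, the right-hand side of \eqref{eq:koszul} is the same for $\bu$ and $\bu'$.
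\end{proof}

\subsection{Special $1$-cycles}\label{sec:frames}
Let $n\ge2$ and fix a nondegenerate hyperplane $H\subset\BV$. Write
\[
\BV=H\oplus\ell',\qquad V=H\oplus\ell ,
\]
so that $\ell$ and $\ell'$ are the two hermitian lines.

\begin{definition}
A \emph{frame} is a weighted basis $\fr=(u_i,w_i)_{1\le i<n}$ of $H$. We put $\CZ(\fr)=\bigcap_i\CZ(u_i,w_i)$ and
\[
\CL(\fr)=\{\text{vertex lattices $L\subset V$ of type $h$ with $u_i\in L^{w_i}$ for all $i$}\}.
\]
A formal $\BZ$-linear combination $\sum_jc_j\fr_j$ of frames is \emph{null} if $\sum_jc_j\one_{\CL(\fr_j)}=0$. For $x\in\BV\setminus H$, we write $\Int(\fr;x,w)$ and $\PDen(\fr;x,w)$ for the values at the weighted basis obtained by appending $(x,w)$ to $\fr$.
\end{definition}

The integral lattices in $V$ or $\BV$ that contain the $\varpi u_i$ are uniformly bounded. Indeed, pairing with the $\varpi u_i$ bounds the projection of a lattice vector to $H$. The integrality of its norm then bounds its projection to the line. In particular, only finitely many vertex lattices contain the $\varpi u_i$.

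Choose a quasi-isogeny $\BE^{n-1}\times\overline\BE\to\BX$ which is given on $\BE^{n-1}$ by a basis of $H$ and makes the two factors orthogonal. The pull-back of $\lambda_\BX$ lifts to $X_0=\CE^{n-1}\times\overline\CE$. The hermitian space $\Hom_F(V_p\CE,V_pX_0)$ is the sum of $H$ and a line. For the principal polarizations, $\Hom_O(T_p\CE,T_p\overline\CE)$ is self-dual, whereas $\Hom_O^\circ(\BE,\overline\BE)$ has no self-dual lattice. So the line is $\ell$, and the space is $V$.

Each vertex lattice $L\subset V$ of type $h$ now defines a group isogenous to $X_0$. This gives a point $z_L\in\CN(O_K)$ for some finite extension $K/\breve F$. These points are distinct, and $z_L$ lies on $\CZ(\fr)$ if and only if $L\in\CL(\fr)$. For $h=0$, the next two results are in \cite{LZ22}.

\begin{lemma}\label{lem:structure}
$Z=\CZ(\fr)$ is the $\varpi$-adic completion of a proper $\breve O$-scheme. Its generic fiber is reduced, with geometric points $z_L$ for $L\in\CL(\fr)$.
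\end{lemma}

\begin{proof}
At a point of $Z(\BF)$, the lattice $M_0$ contains the $\varpi u_i$ and is integral for \eqref{eq:form}. As above, it is bounded. So $\rho$ is bounded, and $Z_\red$ is projective.

Suppose that $Z\otimes\BF$ is not a scheme. Then some morphism $\Spf\BF[[t]]\to Z$ does not factor through $\CN_\red$. The generic fiber of the corresponding group over $\BF[[t]]$ has $\BE^{n-1}$ as an isogeny factor. The complementary factor has dimension one, height $[F:\BQ_p]$ and an action of $F$, so it is isoclinic of the same slope. By (F4), a multiple of every $x\in\BV$ lifts. The morphism then factors through one of the schemes of Lemma \ref{lem:constancy}, a contradiction. Thus $Z$ is $\varpi$-adic and proper.

Let $X\in Z(O_K)$. After inverting $\varpi$, the space $\Fil(X)_1$ has dimension $n-1$ and contains the $u_i(e_1)$, so it is their span. The line $\Fil(X)_0$ is its orthogonal complement. Hence $X$ and $X_0$ have the same rational Hodge filtration. By Grothendieck--Messing theory the quasi-isogeny between them lifts, so $X$ is one of the $z_L$. The same argument shows that a deformation of $X$ to $O_K[\varepsilon]$ inside $Z$ has constant Hodge filtration, and is therefore trivial. So the generic fiber is finite and reduced.

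It follows that the flat part of $Z$ is $\Spf S$ for a finite $\breve O$-algebra $S$. We obtain the required scheme by gluing $\Spec S$ to $Z\otimes\breve O/\varpi^N$ along $\Spec S/\varpi^N$, for $N\gg0$.
\end{proof}

\begin{proposition}\label{prop:vertical}
Let $\sum_jc_j\fr_j$ be null. Then there is a finite $\BZ$-linear combination $C$ of complete curves in $\CN_\red$ such that
\[
\sum_jc_j\Int(\fr_j;x,w)=C\cdot\CZ(x,w)\qquad\text{for all }x\in\BV\setminus H,\ w\in\{\CZ,\CY\}.
\]
\end{proposition}

\begin{proof}
Let $Z=\CZ(\fr)$. By Lemma \ref{lem:structure} and Grothendieck's existence theorem, we may treat $Z$ as a scheme. The cone $\Spec\gr_I\CO_\CN$ has dimension $n$ and lies in the total space of $\CF^\vee|_Z$. By \eqref{eq:koszul}, we obtain $[Z]^{\mathrm{der}}$ by intersecting the cone successively with the $n-1$ coordinate hyperplanes.

On a noetherian scheme, intersecting with a Cartier divisor $E$ lowers the dimension filtration of $G_0$ by one. For an integral subscheme $S\not\subset E$ this is clear. For $S\subset E$ the intersection is $[\CO_S]-[\CO_S(-E)]$, and one chooses a rational section of $\CO_S(-E)$. Hence $[Z]^{\mathrm{der}}$ is a combination of horizontal components, complete curves in $Z_\red$, and closed points.

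By Lemma \ref{lem:structure}, the $n-1$ divisors meet transversally in the generic fiber. So each horizontal component has multiplicity one, and these components cancel in a null combination. Closed points have intersection number zero with any Cartier divisor.
\end{proof}

\section{Weighted local density functions}\label{sec:den}

\subsection{Integration along fibers}
Let $\bu$ be a basis of a hermitian space, with moment matrix $T$. Suppose that $u_1,\dots,u_m$ span a nondegenerate subspace $H$, and let $T'$ be their moment matrix. For $i>m$ let $x_i$ be the projection of $u_i$ to $H$. Let $T''$ be the moment matrix of the vectors $u_i-x_i$. Then
\begin{equation}\label{eq:fubini}
\alpha(M;T,\bw)=q^{(n-m)\val\det T'}\int\delta_\iota(T'')\,d\iota .
\end{equation}
Here $\iota$ runs over the isometric embeddings $H\to M\otimes F$ with $\iota u_i\in M^{w_i}$ for $i\le m$. The measure $d\iota$ is the fiber measure, of total mass $\alpha(M;T',(w_i)_{i\le m})$. The function $\delta_\iota$ is the density of the push-forward, under the moment map, of the measure on
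\[
\{(y_i)_{i>m}:\ y_i\perp\iota H,\ \iota x_i+y_i\in M^{w_i}\}.
\]
Formula \eqref{eq:fubini} is Fubini's theorem. The power of $q$ comes from the Jacobian of the map $H\to F^m$, $x\mapsto((x,u_i))_{i\le m}$, which is used $n-m$ times.

\subsection{A polynomial in two variables}
We let the type of the lattice vary along with its rank. The Gauss sum computation below also underlies Cho's duality theorem \cite[\S3]{Cho22}.

\begin{proposition}\label{prop:poly}
For nonsingular $T$ there is a unique polynomial $P_{T,\bw}(X,Y)$ such that
\[
\alpha(M_{i,j};T,\bw)=q^{(b-a)j-b^2}P_{T,\bw}(\kappa^i,\kappa^j)\qquad\text{for all }i,j\ge0 .
\]
It is locally constant in $T$ and has the following properties.
\begin{enumerate}
\item Every monomial $X^kY^l$ in $P_{T,\bw}$ satisfies $-b\le k-l\le a$.
\item $P_{T^\vee,\bw^\vee}(X,Y)=P_{T,\bw}(Y,X)$.
\item Let $T=(\bu,\bu)$ with $(u_1,w_1)$ extremal, and let $T_\flat=(\bu_\flat,\bu_\flat)$. If \eqref{eq:integral} fails, then $P_{T,\bw}=0$. Otherwise, with $P=1$ in rank zero,
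\[
P_{T,\bw}(X,Y)=\begin{cases}(1-X)\,P_{T_\flat,\bw_\flat}(X/\kappa,Y)&\text{if }w_1=\CZ,\\ (1-Y)\,P_{T_\flat,\bw_\flat}(X,Y/\kappa)&\text{if }w_1=\CY.\end{cases}
\]
\end{enumerate}
\end{proposition}

\begin{proof}
View $B$ as a hermitian form on $F^n$. For lattices $N,N'\subset F^n$, let $e(N,N')$ be the length of $N/\{x\in N:B(x,N')\subset O\}$. This number is symmetric in $N$ and $N'$. Passing to a sublattice of colength $c$ in either argument lowers it by an amount between $0$ and $c$.

We have $\int_O\psi(\zeta x\bar x)\,dx=\kappa^{\max(0,-\val\zeta)}$. Diagonalizing $B$, we see that the average of $\psi(B(x,x))$ over $N$ is $\kappa^{e(N,N)}$. Put $N_0=O^n$ and $N_1=\varpi^{-1}D^{-1}O^n$, and let
\[
k(B)=e(N_0,N_0),\qquad l(B)=e(\varpi N_1,N_1).
\]
The inner integral in \eqref{eq:alpha} is a product over an orthogonal basis of $M_{i,j}$. Each summand $\langle1\rangle$ contributes $\kappa^{k(B)}$, and each summand $\langle\varpi\rangle$ contributes $q^{b-a}\kappa^{l(B)}$. So we take
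\begin{equation}\label{eq:P}
P_{T,\bw}(X,Y)=q^{b^2}\int_{\Herm_n(F)}X^{k(B)}Y^{l(B)}\psi(-\tr BT)\,dB .
\end{equation}
The joint level sets of $k$ and $l$ are compact, open, and stable under the group $1+\varpi\mathrm{M}_n(O)$. So every coefficient of \eqref{eq:P} is constant on the orbit of $T$ under this group. The orbit contains $T+\varpi^N\Herm_n(O)$ for some $N$. Averaging over this coset, we see that only $B\in\varpi^{-N}\Herm_n(O)$ contribute. Thus $P_{T,\bw}$ is a polynomial, locally constant in $T$.

(1) The inclusions $\varpi N_1\subset N_0\subset N_1$ have colengths $a$ and $b$. Hence $e(N_0,N_1)-k\in[0,b]$ and $e(N_0,N_1)-l\in[0,a]$.

(2) Substitute $B=\varpi DB'D$ in \eqref{eq:P}. This exchanges $k$ and $l$. Moreover $\tr BT=\tr B'T^\vee$ and $dB=q^{a^2-b^2}dB'$.

(3) By (2) we may assume $w_1=\CZ$. In rank one, \eqref{eq:P} gives $P=1-X$ when $T$ is a unit. Apply \eqref{eq:fubini} with $m=1$, for $i\ge1$. The total mass is $q^{-j}(1-\kappa^i)$. By \eqref{eq:split}, the integrand equals $\alpha(M_{i-1,j};T_\flat,\bw_\flat)$ if \eqref{eq:integral} holds, and zero otherwise.
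\end{proof}

In rank one, \eqref{eq:P} also gives
\begin{equation}\label{eq:rankone}
\alpha(M_{i,0};\varpi^s,\CZ)=(1-\kappa^i)\sum_{k=0}^s(q\kappa^i)^k .
\end{equation}
For the matrix $\diag(1_{n-h},\varpi^{-1}1_h)$ with weights $(\CZ^{n-h},\CY^h)$, exactly one lattice of type $h$ is counted in \eqref{eq:count}. So (3) gives
\begin{equation}\label{eq:vol}
\vol(K_n^{[h]})=q^{-h(n-h)}\prod_{k=1}^{n-h}(1-\kappa^k)\prod_{k=1}^h(1-\kappa^k).
\end{equation}

\subsection{The correction terms as residues}
Let $T$ be the moment matrix of a basis $\bu$ of $\BV$. Define
\[
R(X,Y)=\frac{q^{-(b-h)^2}\,P_{T,\bw}(\kappa^{n-h}X,\kappa^hY)}{\prod_{k=1}^{n-h}(1-\kappa^kX)\prod_{k=1}^h(1-\kappa^kY)},\qquad
\omega=Y^{h-b}R(Y^{-1},Y)\frac{dY}{(1-Y)^2}.
\]
Since $V$ does not represent $T$, we have $R(1,1)=0$. By Proposition \ref{prop:poly}(3), removing a cancellable vector under condition \eqref{eq:integral} changes neither $R$ nor $h-b$. So it does not change $\omega$.

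\begin{proposition}\label{prop:residue}
We have
\begin{equation}\label{eq:residue}
\PDen(\bu,\bw)=-\partial_XR(1,1)+\sum_{t=0}^{h-1}\Res_{Y=\kappa^{t-h}}\omega .
\end{equation}
If $h=n$, this equals $-\partial_YR(1,1)$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the right-hand side of \eqref{eq:residue}. Suppose first that $h=n$. By Proposition \ref{prop:poly}(1), $Y^{a}P_{T,\bw}(Y^{-1},\kappa^nY)$ is a polynomial of degree at most $n$. So $\omega$ is regular at $0$ and $\infty$. Its only pole not listed in \eqref{eq:residue} is at $Y=1$, with residue $(\partial_YR-\partial_XR)(1,1)$. The residue theorem gives $\Sigma=-\partial_YR(1,1)$.

Now let $h$ be arbitrary. By \eqref{eq:vol}, we have $-\partial_XR(1,1)=\alpha'_T(0,\phi_\bw^{[h]})/\vol(K_n^{[h]})$. The pole at $\kappa^{t-h}$ is at most simple. Up to a factor depending only on $n,h,t$, its residue is
\[
\kappa^{(h-t)b}q^{-(b-h)^2}P_{T,\bw}(\kappa^{n-t},\kappa^t)=q^{nt-h^2}(-q)^{(h-t)b}\,\alpha_T(0,\phi_\bw^{[t]}).
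\]
This vanishes unless $h-t$ is odd. Hence $\Sigma$ is given by the formula defining $\PDen$, with $\beta_t$ replaced by constants $\beta_t'$ that are independent of $T$ and $\bw$.

It remains to check that the $\beta'_t$ solve \eqref{eq:beta}. That is, we need $\Sigma=0$ for $T=\diag(1_{n-s},\varpi1_s)$ and $\bw=\CZ^n$, with $s\in I_h$. Cancelling $n-h$ vectors of unit norm, we may assume $h=n$. A vector of unit norm remains, because $s<h$. By Proposition \ref{prop:poly}(3), $R(1,Y)$ is then identically zero. So $\Sigma=-\partial_YR(1,1)=0$.
\end{proof}

\begin{corollary}\label{cor:anacancel}
Proposition \ref{prop:geocancel} and Lemma \ref{lem:geodual} hold with $\PDen$ in place of $\Int$. Moreover $\PDen(\bu,\bw)$ is locally constant in $\bu$.
\end{corollary}

\begin{proof}
Cancellation preserves $R$ and $\omega$ if \eqref{eq:integral} holds, and both vanish otherwise. By Proposition \ref{prop:poly}(2), the function attached to $(T^\vee,\bw^\vee)$ and type $n-h$ is $R(Y,X)$. So the second claim is the last assertion of Proposition \ref{prop:residue}. Local constancy follows from that of $P_{T,\bw}$.
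\end{proof}

\subsection{Base cases}

\begin{lemma}\label{lem:plane}
Let $Fv\oplus\ell$ be a split hermitian plane, with $\val(v)=s\ge0$. The self-dual lattices in which $v$ is primitive form a single $\mathrm U(\ell)$-orbit. Their number is $d_s$, where $d_0=1$ and $d_s=q^s+q^{s-1}$ for $s\ge1$.
\end{lemma}

\begin{proof}
Choose $e\in\ell$ with $(e,e)=-(v,v)$. In such a lattice $L$, the sublattice $Ov$ and its orthogonal complement have isomorphic discriminant modules. So $L\cap\ell=Oe$. The lattices in question are therefore $Ov+Oe+O\varpi^{-s}(v+ce)$, for $c\in O/\varpi^s$ of norm one. Every such $c$ lifts to an element of $O$ of norm one.
\end{proof}

The rank two case below goes back to \cite{KR11}. We derive it from rank one, using the difference divisors of \cite{Ter13}.

\begin{proposition}\label{prop:base}
Theorem \ref{thm:main} holds for $h=0$ and $n\le2$.
\end{proposition}

\begin{proof}
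Let $n=1$, so that $s=\val(u)$ is odd. By \eqref{eq:rankone} the density is $(1-\kappa X)\sum_{k=0}^s(-X)^k$. Hence $\PDen=\max(0,(s+1)/2)$, in agreement with (F2).

Let $n=2$. The two divisors meet properly in $\Spf\breve O[[t]]$, so $\Int$ is the length of their intersection. Both sides thus depend only on the lattice spanned by $\bu$. We may assume that $\bu=(x,y)$ is orthogonal. The valuations have different parities, say $s=\val(x)>s'=\val(y)$. If $s'<0$ both sides vanish. By induction on $s+s'$, it suffices to show that for $s'\ge0$ both sides drop by $1+q+\dots+q^{s'}$ when $x$ is replaced by $x/\varpi$.

\emph{Geometric side.} Choose $u\notin Fx\cup Fy$ of unit norm. Then $\CZ(u)\cong\Spf\breve O$, and we may take $t$ to be its equation. Let $z\in Fx\cup Fy$ be nonzero with $k=\val(z)\ge0$. By Lemmas \ref{lem:structure} and \ref{lem:plane}, the effective divisor $\CZ(z)-\CZ(z/\varpi)$ is cut out by a distinguished polynomial in $t$ of degree $d_k$.

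If $k\ge1$, then $(z,u)\in\varpi O$, because $\BV$ is anisotropic. By Proposition \ref{prop:geocancel} and (F2), the divisor then meets $\CZ(u)$ with multiplicity one. So the polynomial is Eisenstein, and its roots have valuation $1/d_k$. If $k=0$, the root has valuation at least $1$.

Thus the equation of $\CZ(y)$ has degree $1+q+\dots+q^{s'}$, and all its roots have valuation greater than $1/d_s$. Its resultant with the equation of $\CZ(x)-\CZ(x/\varpi)$ therefore has valuation $1+q+\dots+q^{s'}$.

\emph{Analytic side.} Let $\alpha(s,s')$ be the density of $\diag(\varpi^s,\varpi^{s'})$ for $M=M_{2+2r,0}$. By scaling, the pairs whose first vector lies in $\varpi M$ contribute $X^2\alpha(s-2,s')$. By \eqref{eq:rankone}, the primitive vectors of norm $\varpi^s$ have mass
\[
\alpha(M;\varpi^s,\CZ)-q^{-2}X^2\alpha(M;\varpi^{s-2},\CZ)=(1-\kappa X)(1-\kappa^2X).
\]
The orthogonal complement in $M$ of such a vector is $\langle\varpi^s\rangle\oplus M_{2r,0}$. As $s>s'$, it represents $\varpi^{s'}$ with density $q^{-s}\alpha(M_{2r,0};\varpi^{s'},\CZ)$. So \eqref{eq:fubini} gives
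\[
\alpha(s,s')=X^2\alpha(s-2,s')+(1-\kappa X)(1-\kappa^2X)(1-X)\sum_{k=0}^{s'}(qX)^k .
\]
Now differentiate at $X=1$, where $\alpha(s-2,s')$ vanishes, and divide by \eqref{eq:vol}.
\end{proof}

\section{Local modularity on the geometric side}\label{sec:geomod}
In this section we prove Theorem \ref{thm:modularity}. We may assume that $C$ is irreducible, and we replace it by its normalization. Let $\CO$ be the structure sheaf of the perfection of $C$. Degrees of vector bundles and the valuations $\ord_P$ extend to the perfection, with values in $\BZ[1/p]$. The order of a section of a vector bundle is the minimum of the orders of its coordinates.

\subsection{A finite Fourier transform}
Let $\Omega$ be a finite-dimensional $\BF_{q^2}$-vector space, with dual $\Omega^*$. Let $\tau$ act on $\Omega\otimes\CO$ by the $q^2$-th power map on $\CO$. Consider subbundles $U\subset U'\subset\Omega\otimes\CO$ of ranks $i$ and $i+1$ such that $\tau U\subset U'$. For $x\in\Omega$ and $y\in\Omega^*$ put
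\[
\mu(x)=\begin{cases}\sum_P\ord_P(x\bmod U)&\text{if }x\notin U,\\ \deg(U'/U)&\text{if }x\in U,\end{cases}
\qquad
\nu(y)=\begin{cases}\sum_P\ord_P(y|_{U'})&\text{if }y|_{U'}\ne0,\\ -\deg(U'/\tau U)&\text{if }y|_{U'}=0.\end{cases}
\]
Such pairs $(U,U')$ are the toy shtukas of Z.~Ding \cite{Din18}, who describes the principal horospherical divisors on their moduli space. The next statement is a numerical counterpart of that description. We prove it directly, using Drinfeld's partial Frobenius.

\begin{proposition}\label{prop:toy}
Let $\psi_0$ be a nontrivial character of $\BF_{q^2}$. Then for all $y\in\Omega^*$,
\[
\sum_{x\in\Omega}\mu(x)\psi_0(y(x))=-q^{2i}\nu(y).
\]
\end{proposition}

\begin{proof}
If $\Omega_0\subset\Omega$ has dimension $i$, the transform of $\one_{\Omega_0}$ is $q^{2i}\one_{\Omega_0^\perp}$.

Suppose that $U=\tau U$, so that $U=\Omega_0\otimes\CO$. Then $\mu=\deg(U'/U)\one_{\Omega_0}$. Each $y\in\Omega_0^\perp$ is a section of $(U'/U)^{-1}$, and any other $y$ vanishes nowhere on $U'$. So $\nu=-\deg(U'/U)\one_{\Omega_0^\perp}$, and the claim holds. This covers $i=0$.

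Suppose that $U\ne\tau U$. Then $U+\tau U=U'$ generically. Let $d_P$ be the order of vanishing of $\tau U\to U'/U$ at $P$. We have $d_P>0$ exactly when the fiber of $U$ at $P$ is $\tau$-stable. It is then of the form $\Omega_P\otimes\BF$ with $\Omega_P\subset\Omega$.

Put $U^-=U\cap\tau^{-1}U$. The pair $(U^-,U)$ is of the same kind, with ranks $i-1$ and $i$. Let $\mu^-,\nu^-$ be its functions. By induction on $i$, it suffices to prove
\begin{equation}\label{eq:recursion}
\mu=q^2\mu^-+\sum_Pd_P\one_{\Omega_P},\qquad \nu^-=\nu+\sum_Pd_P\one_{\Omega_P^\perp}.
\end{equation}
Note that $x\in U$ if and only if $x\in U^-$, and that $y|_{U'}=0$ if and only if $y|_U=0$. For such $x$ and $y$, we get \eqref{eq:recursion} by taking degrees. Indeed, both maps of line bundles
\[
\tau U/\tau U^-\to U'/U,\qquad U/\tau U^-\to U'/\tau U
\]
have divisor $\sum_Pd_PP$.

For the other $x$ and $y$ we check \eqref{eq:recursion} one point at a time. We use that
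\[
q^2\ord_P(x\bmod U^-)=\ord_P(x\bmod U\cap\tau U).
\]
If $d_P=0$, then $U+\tau U=U'$ near $P$. So the order of $x$ modulo $U\cap\tau U$ is the smaller of its orders modulo $U$ and modulo $\tau U$. Likewise the order of $y|_{U'}$ is the smaller of the orders of $y|_U$ and $y|_{\tau U}$. In both cases the minimum is attained for $U$, because $\tau$ multiplies orders by $q^2$.

Let $d_P>0$. If $x\notin\Omega_P$, or if $y\notin\Omega_P^\perp$, the orders concerned are zero. Choose a complement of $\Omega_P$ in $\Omega$. Near $P$, the bundle $U$ is the graph of a matrix $\theta$ that vanishes at $P$, and $\tau U$ is the graph of $\tau\theta$. The difference has rank one, so
\[
\theta-\tau\theta=\delta\,\eta(\cdot)\,v
\]
with a scalar $\delta$, a primitive covector $\eta$ and a primitive vector $v$. Then $U'=U\oplus\CO v$ and $\ord_P\delta=d_P$, and $U\cap\tau U$ is the graph of $\theta$ over $\ker\eta$. For $x\in\Omega_P$ and $y\in\Omega_P^\perp$, the entries of $\theta x$ and $y\theta$ vanish at $P$. Applying $1-\tau$ therefore does not change their orders. Hence
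\begin{align*}
\ord_P(x\bmod U)&=\ord_P(\theta x)=d_P+\ord_P\eta(x),\\
\ord_P(y|_U)&=\ord_P(y\theta)=d_P+\ord_Py(v).
\end{align*}
It follows that
\begin{align*}
\ord_P(x\bmod U\cap\tau U)&=\min\bigl(\ord_P\eta(x),\ord_P(\theta x)\bigr)=\ord_P\eta(x),\\
\ord_P(y|_{U'})&=\min\bigl(\ord_Py(v),\ord_P(y\theta)\bigr)=\ord_Py(v).
\end{align*}
This proves \eqref{eq:recursion}.
\end{proof}

\subsection{Local multiplicities}
Let $R$ be the stalk of $\CO$ at a closed point $P$. It is a perfect valuation ring.

\begin{lemma}\label{lem:display}
Let $M$ be the Dieudonn\'e module of $X$ over $R$. Let $0\ne x\in\BV$ satisfy $y=\varpi x\in M$. Then the order of $y$ in $M/\varpi M$ is $q$ times the order at $P$ of an equation of $\CZ(x)$. The same holds for $X^\vee$ and $\CY(x)$.
\end{lemma}

\begin{proof}
Let $0\ne c\in R$. We must show that $x$ is a homomorphism over $R/c$ if and only if $y\in\varpi M+[c^q]M$.

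Let $J=W(cR)$. The display of $X$ over $R/c$ is the reduction of $(M,\sV M,\sF,\sV^{-1})$ modulo $JM$. By (F3), the $O$-linear homomorphisms $\BE\to X$ over $R/c$ are the maps $e_0\mapsto m$, $e_1\mapsto\sV m$, where $m\in M_0$ satisfies $\sF m\equiv\sV m$ modulo $JM$. So $x$ is a homomorphism over $R/c$ if and only if there is $m\in M_0$ with
\begin{equation}\label{eq:m}
(\sF-\sV)m\in JM,\qquad y-\varpi m\in JM .
\end{equation}

Suppose that $y=\varpi m+[c^q]m'$. Since $\sF y=\sV y$, we get
\[
\varpi(\sF-\sV)m=[c]\sV m'-[c^{q^2}]\sF m'\in[c]M.
\]
As $(\varpi,[c])$ is a regular sequence, $(\sF-\sV)m\in[c]M$. Thus \eqref{eq:m} holds.

Conversely, assume \eqref{eq:m} and put $z=y-\varpi m$. We have $\sigma(J)=W(c^qR)$ and $\sigma(J)\cap\varpi W(R)=\varpi J$. Hence
\[
\sV z=\sF z+\varpi(\sF-\sV)m\in\sigma(J)M\cap\sV M .
\]
Choose a decomposition $M=M'\oplus M''$ with $\sV M=M'\oplus\varpi M''$. The intersection above is $\sigma(J)M'\oplus\varpi JM''$, which lies in $J\cdot\sV M=\sV(\sigma(J)M)$. So $z\in\sigma(J)M\subset\varpi M+[c^q]M$.
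\end{proof}

\subsection{Proof of Theorem \ref{thm:modularity}}
The Dieudonn\'e module of $X$ gives two lattices in $\BV\otimes_OW(\CO)$,
\[
A=M_0,\qquad A'=\sV^{-1}M_1 .
\]
Both $A$ and $\tau A$ lie in $A'$ with colength one. Let $\Lambda=A\cap\BV$, computed at the generic point, and write $\Lambda_W$ for its scalar extension.

We claim that $\varpi A'\subset\Lambda_W$ at the generic point. We prove this for all pairs $A\subset A'\supset\tau A$ of colength one, by induction on the length of $A/\Lambda_W$ (compare \cite[Proposition 2.17]{RZ96}). If $A=\tau A$, then $A=\Lambda_W$ and the claim is clear. Otherwise $A'=A+\tau A$. The induction hypothesis for the pair $(A\cap\tau^{-1}A,A)$ gives $\varpi A\subset\Lambda_W$, and the claim follows.

The inclusions $\Lambda_W\subset A\subset A'\subset\varpi^{-1}\Lambda_W$ are closed conditions, so they hold on all of $C$. Their colengths are constant. Hence
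\[
U=A/\Lambda_W,\qquad U'=A'/\Lambda_W
\]
are subbundles of $\Omega\otimes\CO$, where $\Omega=\varpi^{-1}\Lambda/\Lambda$. They form a pair as in Proposition \ref{prop:toy}, of ranks $i$ and $i+1$ say. We identify $\Omega^*$ with $\Lambda^\sharp/\varpi\Lambda^\sharp$ by the pairing $\varpi(x,y)\bmod\varpi$. We view $\mu$ and $\nu$ as Schwartz functions on $\BV$, supported on $\varpi^{-1}\Lambda$ and $\Lambda^\sharp$. We claim that
\begin{equation}\label{eq:munu}
\mu(x)=q\;C\cdot\CZ(x),\qquad \nu(y)=q^2\;C\cdot\CY(y).
\end{equation}

If $x\notin\varpi^{-1}\Lambda$, then $\CZ(x)$ does not meet $C$. If $x\in\varpi^{-1}\Lambda\setminus\Lambda$, the first identity is Lemma \ref{lem:display}, because $(\Omega\otimes\CO)/U$ is a subbundle of $\varpi^{-1}A/A$. If $x\in\Lambda$, then $C$ maps into $\CZ(x)$. The identity then follows from \eqref{eq:normal}, since $\sV^{-1}$ identifies $A'/A$ with $\sigma^*\Lie(X)_1$.

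Let $B$ be the degree zero part of the Dieudonn\'e module of $X^\vee$. It is the dual of $M_1$. By \eqref{eq:form}, we have $(\sV^{-1}m,y)=\sigma\langle m,y\rangle$ for $m\in M_1$ and $y\in\BV$. So the coordinates of the functional $(\cdot,y)$ on $A'$ are obtained by applying $\sigma$ to the coordinates of $y$ in $B$.

In particular, $\CY(y)$ does not meet $C$ if $y\notin\Lambda^\sharp$. If $y\in\Lambda^\sharp$ and $y|_{U'}\ne0$, the second identity in \eqref{eq:munu} follows from Lemma \ref{lem:display}. If $y|_{U'}=0$, then $C$ maps into $\CY(y)$. The identity again follows from \eqref{eq:normal}, since $\Lie(X^\vee)_1$ is dual to $\sV M_1/\varpi M_0\cong\tau^{-1}A'/A$.

Finally, at any closed point the inclusions $\Lambda_W\subset A\subset B\subset\Lambda^\sharp_W$ have colengths $i$, $h$ and $i+1$. Here the last one is dual to $\Lambda_W\subset A'$. So $\vol(\Lambda)=q^{-2i-h-1}$, and Proposition \ref{prop:toy} gives $\wh\mu=-q^{-h-1}\nu$. By \eqref{eq:munu}, this is the assertion of the theorem. \qed

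\section{Local modularity on the analytic side}\label{sec:anamod}
We keep the notation of \S\ref{sec:frames}. The argument of this section is an explicit local use of two known facts. One is Ikeda's description of Fourier--Jacobi coefficients of Eisenstein series \cite{Ike94}. The other is the splitting of the principal series of $\mathrm U(1,1)$ into two Weil representations \cite{KS97}. We prove what we need.

\subsection{Gauss integrals}
Let $E$ be a hermitian space of dimension $d$, and put $\epsilon(E)=(-1)^{\val\det E}$. For $\varphi\in\CS(E)$ and $\zeta\in F_0$ let
\[
g_\varphi(\zeta)=\int_E\varphi(y)\psi(\zeta(y,y))\,dy .
\]
Weil's formula for the Fourier transform of a quadratic character \cite{Wei64} reads
\begin{equation}\label{eq:weil}
g_{\wh\varphi}(\zeta)=\epsilon(E)\,\kappa^{-d\val\zeta}\,g_\varphi(-\zeta^{-1})\qquad(\zeta\ne0).
\end{equation}

Let $\varphi\in\CS(\ell)$ and $f\in\CS(\ell')$ be invariant under the group $F^1$ of norm one elements. The norms of nonzero vectors of $\ell$ and of $\ell'$ partition $F_0^\times$. So there is a unique function $\varrho_{\varphi,f}$ on $F_0^\times$ that pulls back to $\varphi$ and to $f$. Both norm maps push the measure forward to $(1+q^{-1})\,d\xi$ on their images. Hence
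\begin{equation}\label{eq:rho}
g_\varphi(\zeta)+g_f(\zeta)=(1+q^{-1})\int_{F_0}\varrho_{\varphi,f}(\xi)\psi(\zeta\xi)\,d\xi .
\end{equation}

\begin{lemma}\label{lem:twolines}
Let $g$ be a locally constant function on $F_0$ with $g(\zeta/\varpi)=\kappa g(\zeta)$ for $|\zeta|$ large. Then $g=g_\varphi+g_f$ for a unique pair $(\varphi,f)$ as above.
\end{lemma}

\begin{proof}
Uniqueness follows from \eqref{eq:rho}. If $\varphi(0)\ne0$, then by \eqref{eq:weil} the function $g_\varphi$ is a nonzero multiple of $\kappa^{-\val\zeta}$ for $|\zeta|$ large. So we may assume that $g$ has compact support. It is then the Fourier transform of a Schwartz function on $F_0$, and \eqref{eq:rho} applies.
\end{proof}

\subsection{Differentiating the functional equation}

\begin{proposition}\label{prop:anamod}
If $\sum_jc_j\fr_j$ is null, then the pair of functions $x\mapsto\sum_jc_j\PDen(\fr_j;x,w)$, for $w=\CZ,\CY$, is modular.
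\end{proposition}

\begin{proof}
By \eqref{eq:count}, each correction term is a finite linear combination of pairs
\[
(\one_\Lambda,\,-q^{h-t}\one_{\Lambda^\sharp}),
\]
with $\Lambda\subset\BV$ a vertex lattice of type $t$. These pairs are modular. It remains to treat the terms $\alpha'$.

For $x\in H$ and $\xi\in F_0^\times$, form the space $H\oplus Fe$ with $(e,e)=\xi$. Let $T_j$ and $\bw_j$ be the moment matrix and the weight vector of $\fr_j$ followed by $(x+e,w)$. Define a polynomial in $X$ by
\[
\Phi^w(x,\xi;q^{-2r})=\sum_jc_j\,\alpha_{T_j}(r,\phi^{[h]}_{\bw_j}).
\]
It is locally constant in $\xi$. It vanishes at $X=1$. This is clear if $Fe\cong\ell'$, and it follows from \eqref{eq:count} and nullity if $Fe\cong\ell$.

\emph{Step 1: the functional equation.} Let $M=M_{n-h+2r,h}$ and $X=q^{-2r}$. Apply \eqref{eq:fubini} with $m=n-1$. We get a finite signed measure $d\iota$ on the embeddings $H\to M\otimes F$, independent of $x$ and $w$, such that
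\[
G^w(x,\zeta;X):=\int_{F_0}\Phi^w(x,\xi;X)\psi(\zeta\xi)\,d\xi=\int\!\!\int_{(\iota H)^\perp}\one_{M^w}(\iota x+y)\,\psi(\zeta(y,y))\,dy\,d\iota .
\]
There is a lattice $N\subset H$, independent of $r$, with $\iota N\subset M$ on the support of $d\iota$. As a function of $x$, therefore, $G^w$ is $N$-invariant and supported on $N^\sharp$. The norms $(y,y)=(\iota x+y,\iota x+y)-(x,x)$ that occur are then bounded. So, uniformly in $r$, the function $\Phi^w$ has bounded support in $\xi$, and $G^w$ is invariant under small translations of $\zeta$.

The space $(\iota H)^\perp$ has dimension $2r+1$ and sign $\epsilon(\ell)$. Apply \eqref{eq:weil} to it, and use $\wh{\one_M}=q^{-h}\one_{M^\sharp}$. We obtain
\begin{equation}\label{eq:FE}
q^{-h}G^\CY(x,\zeta;X)=\epsilon(\ell)\,(\kappa X)^{-\val\zeta}\,\wh{G^\CZ}(x,-\zeta^{-1};X),
\end{equation}
where the Fourier transform is taken in $x\in H$. Both functions are constant in $\zeta$ near $0$. So for both weights, uniformly in $r$,
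\begin{equation}\label{eq:tail}
G^w(x,\zeta/\varpi;X)=\kappa X\,G^w(x,\zeta;X)\qquad\text{for $|\zeta|$ large.}
\end{equation}

\emph{Step 2: interpolation in $X$.} We have
\begin{equation}\label{eq:difference}
G^w(x,\zeta;X)-G^w(x,0;X)=\int_{F_0}\Phi^w(x,\xi;X)\bigl(\psi(\zeta\xi)-1\bigr)\,d\xi .
\end{equation}
The integrand is supported on a compact subset of $F_0^\times$ that is independent of $r$. So \eqref{eq:difference} is a polynomial in $X$. By \eqref{eq:tail}, $(1-\kappa X)G^w(x,0;X)$ is a polynomial too. Thus $G^w$ is a rational function of $X$, regular at $X=1$, and \eqref{eq:FE}--\eqref{eq:difference} are identities of rational functions.

The case $r=0$ shows that $G^w$ vanishes at $X=1$. Denote $-\frac{d}{dX}\big|_{X=1}$ by a dot. Then the functions $\dot G^w$ satisfy \eqref{eq:FE} and \eqref{eq:tail} with $X=1$. They also inherit the support and invariance properties of Step 1.

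\emph{Step 3: separating the two lines.} Apply Lemma \ref{lem:twolines} for each $x$. We get $\varphi^w\in\CS(H\oplus\ell)$ and $f^w\in\CS(H\oplus\ell')$, invariant under $F^1$ in the second variable, with
\[
(1+q^{-1})\,\dot G^w(x,\cdot)=g_{\varphi^w(x,\cdot)}+g_{f^w(x,\cdot)} .
\]
Compare \eqref{eq:rho} with the derivative of \eqref{eq:difference}. On a compact open subgroup of $F_0$, the functions $\psi(\zeta\xi)-1$ span all locally constant functions that vanish at $0$. Hence $\dot\Phi^w(x,\cdot)=\varrho_{\varphi^w(x,\cdot),f^w(x,\cdot)}$. In particular,
\[
\dot\Phi^w(x,(y,y))=f^w(x+y)\qquad\text{for }0\ne y\in\ell'.
\]
So $f^w$ is the combination of derivatives $\alpha'$ that we have to study, extended to a Schwartz function on $\BV$.

Since $\epsilon(\ell')=-\epsilon(\ell)$, equations \eqref{eq:FE} and \eqref{eq:weil} give, for each $x$,
\[
q^{-h}\bigl(g_{\varphi^\CY}+g_{f^\CY}\bigr)=g_{\wh{\varphi^\CZ}}-g_{\wh{f^\CZ}} .
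\]
Here the Fourier transforms are taken on $V$ and on $\BV$. The uniqueness in Lemma \ref{lem:twolines} yields $\wh{f^\CZ}=-q^{-h}f^\CY$.
\end{proof}

\section{Proof of the Kudla--Rapoport conjecture}\label{sec:proof}

\subsection{Two lemmas}
The first lemma is the uncertainty principle of \cite[\S8.1]{LZ22}.

\begin{lemma}\label{lem:uncertainty}
Let $f\in\CS(\BV)$. If $f$ is supported on $\{\val\ge1\}$ and $\wh f$ is supported on $\{\val\ge0\}$, then $f=0$.
\end{lemma}

\begin{proof}
Consider the Weil representation of $\mathrm{SL}_2(F_0)$ on $\CS(\BV)$. The hypotheses say that $f$ is fixed by $\left(\begin{smallmatrix}1&\varpi^{-1}O_{F_0}\\0&1\end{smallmatrix}\right)$ and by $\left(\begin{smallmatrix}1&0\\O_{F_0}&1\end{smallmatrix}\right)$. These subgroups generate $\mathrm{SL}_2(F_0)$. So $\psi(\zeta(x,x))f(x)=f(x)$ for all $\zeta\in F_0$. Thus $f$ is supported on the isotropic cone, which has empty interior.
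\end{proof}

\begin{lemma}\label{lem:span}
Assume that $n\ge3$ or $(n,h)=(2,1)$. For every frame $\fr$ there is a null combination $\fr-\sum_jc_j\fr_j$ in which each $\fr_j$ contains a cancellable vector.
\end{lemma}

\begin{proof}
The set $\CL(\fr)$ is finite and stable under $\mathrm U(\ell)$. So it suffices to express the characteristic function of one orbit $\mathrm U(\ell)L$ through frames of the required kind.

We first write $L=L_1\oplus L_2$, where $L_1\subset H$, and where $L_2$ has rank at most two and satisfies $L_2=L_2^\sharp$ or $L_2=\varpi L_2^\sharp$. Let $e$ generate $L\cap\ell$. Suppose that $e\notin\varpi L^\sharp$. If $(e,e)$ is a unit, take $L_2=Oe$. If not, choose $e'\in L$ with $(e,e')=1$ and take $L_2=Oe+Oe'$. In both cases $L_2$ is self-dual, so it splits off, and its complement is orthogonal to $\ell$. If $e\in\varpi L^\sharp$, apply the same argument to $e/\varpi$ and to $L^\sharp$, which is a vertex lattice for the form $\varpi(\,,)$.

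By the assumption on $(n,h)$, we have $L_1\ne0$. Choose an orthogonal basis of $L_1$. Give weight $\CZ$ to its vectors of valuation $0$. Divide the other vectors by $\varpi$ and give them weight $\CY$. The resulting tuple $\mathbf g$ consists of cancellable vectors. By \eqref{eq:split}, the vertex lattices of type $h$ that satisfy the conditions imposed by $\mathbf g$ are the $L_1\oplus L_2'$, with $L_2'$ of the same type as $L_2$.

If $L_2$ has rank one, then $\mathbf g$ is a frame and $\CL(\mathbf g)=\{L\}$. If $L_2$ has rank two, let $v$ generate $L_2\cap H$, and give $v$ and $v/\varpi$ weight $\CZ$. Apply Lemma \ref{lem:plane}, after rescaling the form if necessary. It gives
\[
\one_{\mathrm U(\ell)L}=\one_{\CL(\mathbf g,v)}-\one_{\CL(\mathbf g,v/\varpi)} .\qedhere
\]
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\Delta=\Int-\PDen$. It is symmetric in the $n$ weighted vectors. We argue by induction on $n$. By Lemma \ref{lem:geodual} and Corollary \ref{cor:anacancel}, the case $h=n$ follows from the case $h=0$. So we assume $h<n$. By Proposition \ref{prop:base}, we may also assume that $n\ge3$ or $(n,h)=(2,1)$. Proposition \ref{prop:geocancel}, Corollary \ref{cor:anacancel} and the induction hypothesis give
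\begin{equation}\label{eq:IH}
\Delta(\bu,\bw)=0\quad\text{whenever some $(u_i,w_i)$ is cancellable.}
\end{equation}

By Lemma \ref{lem:constancy} and Corollary \ref{cor:anacancel}, $\Delta$ is locally constant in $\bu$. So we may assume that $u_1,\dots,u_{n-1}$ span a nondegenerate hyperplane $H$. With their weights they form a frame $\fr$. Put
\[
\Delta^w(x)=\Delta(\fr;x,w)\qquad\text{for }x\in\BV\setminus H.
\]
Choose a null combination $\fr-\sum_jc_j\fr_j$ as in Lemma \ref{lem:span}. By \eqref{eq:IH}, the frames $\fr_j$ contribute nothing to $\Delta$. Therefore the pair $(\Delta^\CZ,\Delta^\CY)$ is modular, by Proposition \ref{prop:vertical}, Theorem \ref{thm:modularity} and Proposition \ref{prop:anamod}.

If $\val(x)<0$, then $\CZ(x)$ is empty and all the densities for weight $\CZ$ vanish, so $\Delta^\CZ(x)=0$. If $\val(x)=0$, then $\Delta^\CZ(x)=0$ by \eqref{eq:IH}. In the same way, $\Delta^\CY(x)=0$ if $\val(x)<-1$. For $\val(x)=-1$ we again have $\Delta^\CY(x)=0$. This follows from \eqref{eq:IH} if $h>0$, and from $\Delta^\CY=\Delta^\CZ$ if $h=0$.

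Since $\BV\setminus H$ is dense, the Schwartz extensions of $\Delta^\CZ$ and $\Delta^\CY$ are supported on $\{\val\ge1\}$ and $\{\val\ge0\}$ respectively. Lemma \ref{lem:uncertainty} gives $\Delta^\CZ=\Delta^\CY=0$. Taking $(x,w)=(u_n,w_n)$ completes the proof.
\end{proof}

\end{document}
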